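\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sob}{\mathfrak{s}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
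\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp Band Edges and Localization for Random\\ Schr\"odinger Operators at Weak Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model on $\Z^d$, $d\ge3$, at small disorder $\gamma$ and near the bottom of the unperturbed band. We prove that the band has a sharp edge: below it the spectrum is localized, and above it the integrated density of states follows the free power law. The two regimes are separated by a window of width $O(\gamma^4|\ln\gamma|^4)$ if $d=3$ and $\ee^{-c/\gamma^2}$ if $d\ge4$. For Gaussian disorder and $d\ge5$ we find the exact width, $\ee^{-(S+o(1))/\gamma^2}$, where $S$ is given by the best constant in a discrete Sobolev inequality. Localization holds up to this distance from the edge, waves propagate freely from this distance on, and the wave at the bottom of the band has lifetime $\ee^{(S+o(1))/\gamma^2}$.
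\end{abstract}

\section{Introduction}

We consider the Anderson model on $\ell^2(\Z^d)$, $d\ge3$:
\begin{equation}
H=-\Delta+\gamma\omega\;,\qquad (-\Delta f)(x)=\sum_{y\sim x}\big(f(x)-f(y)\big)\;.
\end{equation}
Here $\omega$ is multiplication by i.i.d.\ random variables $\omega_x$, and $\gamma>0$ is small. The operator $-\Delta$ has symbol $e(k)=2\sum_j(1-\cos k_j)$ and spectrum $[0,4d]$. Disorder moves the bottom of this band and attaches to it a tail of localized states. We ask where the tail ends and the band begins, and how sharply the two can be told apart.

Our starting point is the work of Fresta \cite{Fresta}. By a supersymmetric cluster expansion he controls the averaged Green's function, and proves localization, at distance $\gamma|\ln\gamma|^\alpha$ from the unperturbed band. He expects this to be the limit of a single-scale expansion. The physics literature predicts a much finer picture when $d>4$. Disorder is then irrelevant at the edge in the sense of the renormalization group, so the edge should stay sharp to all orders in $\gamma$ and be smeared only by rare wells of the potential \cite{HarrisLubensky,Suslov,SGR}. The dimension $d=4$ is critical. The same competition between irrelevant disorder and rare wells occurs in Weyl semimetals \cite{NHS,Wilson}, which motivated \cite{Fresta}. Rigorous multiscale treatments of the two problems were given for hierarchical models in \cite{Bovier,AFP}. Here we treat the band edge of the lattice model itself.
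\medskip

We first fix some definitions. For $W\subset\Z^d$ let $H_W=\I_WH\I_W$, acting on $\ell^2(W)$. For $\im z>0$ set $G_W(z)=(H_W-z)^{-1}$, $G=G_{\Z^d}$ and $\G=\E\,G$. The integrated density of states (IDS) is
\[
\cN(E)=\E\,\langle\delta_0,\I_{(-\infty,E]}(H)\delta_0\rangle\;.
\]
The \emph{spectral function} at momentum $k$ is the probability measure $\mu_k$ defined by
\begin{equation}\label{eq:muk}
\widehat\G(k,z):=\sum_y\G(0,y;z)\,\ee^{\ii k\cdot y}=\int\frac{\mu_k(\dd E)}{E-z}\;.
\end{equation}
It is the energy distribution of the plane wave $\ee^{\ii k\cdot x}$, and at $\gamma=0$ it is the point mass at $e(k)$. We say that $H$ is \emph{localized} on an interval if almost surely its spectrum there is pure point with exponentially decaying eigenfunctions, and dynamical localization holds on compact subintervals. For $d\ge5$ we define
\begin{equation}\label{eq:S}
\sob:=\sup_{f}\frac{\|f\|_{\ell^4}^2}{\langle f,-\Delta f\rangle}\;,\qquad S:=\frac1{2\sob^2}\;,
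\end{equation}
where the supremum is over nonzero $f$ of finite support. Thus $S$ is the infimum of $\frac12\|h\|_{\ell^2}^2$ over the potentials $h$ for which $-\Delta+h$ has negative spectrum.
\medskip

We make the following assumptions on the disorder.
\begin{enumerate}
\item[(H1)] The variable $\omega_x$ has a bounded density, and $\omega_x=T(g_x)$, where the $g_x$ are independent standard Gaussians and $T$ is $1$-Lipschitz. This is assumed throughout.
\item[(H2)] The $\omega_x$ are standard Gaussians and $d\ge5$. This is assumed only in Section~\ref{sec:window}.
\end{enumerate}
The uniform distribution satisfies (H1); see the appendix.

\subsection{Results}

In Section~\ref{sec:edge} we prove Theorem~\ref{thm:edge}, which holds for all $d\ge3$. Set
\begin{equation}\label{eq:delta}
\delta_\gamma:=\begin{cases}
C\gamma^4|\ln\gamma|^4& d=3\;,\\
\exp(-c\gamma^{-2})& d\ge4\;,\\
\exp(-c\gamma^{-d/2})& d\ge5\text{ and $\omega_x$ bounded}\;.
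\end{cases}
\end{equation}
Informally, the theorem reads as follows.
\medskip

\noindent\textbf{Theorem.} \textit{Assume (H1). For small $\gamma$ there is an energy $E_\gamma$ such that:
\begin{itemize}
\item[\textbf{(i)}] $H$ is localized on $(-\infty,E_\gamma-\delta_\gamma]$.
\item[\textbf{(ii)}] $\cN(E_\gamma-\delta_\gamma)\le\delta_\gamma^{\,d}$, whereas $\cN(E_\gamma+\delta)$ is comparable to $\delta^{d/2}$ for all $\delta\in[\delta_\gamma,1]$.
\end{itemize}}

Statement (ii) determines $E_\gamma$ up to $O(\delta_\gamma)$ and identifies it as the edge of the band. Statement (i) therefore covers the whole Lifshitz tail, except for a window of that size.

Localization in the tail at weak disorder was proved by Aizenman \cite{Aizenman}, Wang \cite{Wang} and Klopp \cite{Klopp}, on successively larger intervals. Following Spencer \cite{Spencer}, Elgart \cite{Elgart} extracted the shift of order $\gamma^2$ in $d=3$ and reached precision $\gamma^{4-\eps}$. All these results, and that of \cite{Fresta}, have the precision of a fixed power of $\gamma$. For $d\ge4$, (i) and (ii) go beyond all orders. For $d=3$ they reach, up to logarithms, the scale $\gamma^4$ of the continuum Anderson Hamiltonian \cite{Labbe}. In $d=4$, the resolvent on a torus of side $L$ with $\gamma^2\ln L$ small has recently been studied by diagrammatic methods \cite{GabrielRosati,DengShen}. We use the same range of scales in that dimension, but a different method, and our conclusions concern the infinite system.
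\medskip

In Section~\ref{sec:window} we prove Theorem~\ref{thm:window}, which gives the exact width of the window for Gaussian disorder. Let $E_*$ be the smallest median of $\mu_0$. For $0<\eps<S$ set
\begin{equation}
\Gamma_+:=\ee^{-(S-\eps)/\gamma^2}\;,\qquad\Gamma_-:=\ee^{-(S+\eps)/\gamma^2}\;.
\end{equation}

\noindent\textbf{Theorem.} \textit{Assume (H2), fix $\eps$ and let $\gamma\to0$.
\begin{itemize}
\item[\textbf{(iii)}] $H$ is localized on $(-\infty,E_*-\Gamma_+]$. At small distance $\delta\ge\Gamma_+$ below $E_*$, fractional moments of $G$ and the averaged Green's function decay at rate $c\sqrt\delta$.
\item[\textbf{(iv)}] On every small energy scale $\delta\ge\Gamma_+$, the operator $H-E_*$ acts on long waves like $-\Delta$. In particular such waves move ballistically on the time scale $1/\delta$.
\item[\textbf{(v)}] This fails on the scale $\Gamma_-$: the mass that $\mu_0$ gives to any interval of length $\Gamma_-$ tends to zero.
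\item[\textbf{(vi)}] $\Gamma_-\le\cN(E_*)\le\Gamma_+$.
\end{itemize}}

By (iv) and (v), the wave at the bottom of the band has lifetime $\exp((S+o(1))/\gamma^2)$. Its inverse is the precision to which the edge is defined, and by (iii) localization holds up to that precision. To our knowledge these statements are new.

We do not prove delocalization above the window: (iv) concerns finite, though exponentially long, times. So the edge bounds the mobility edge only from below. For weak uniform disorder, absolutely continuous spectrum on an interval that does not depend on $\gamma$ was recently obtained in \cite{OpenAI}. We do not use that result.
\medskip

The proofs involve no expansion in $\gamma$. We work with the ground state $u$ on a large torus, whose eigenvalue takes the place of all counterterms. If $\ln u$ oscillates little, the ground state transformation turns $H$ into a diffusion with good heat kernel bounds. These bounds show that $\ln u$ depends weakly on the potential. Gaussian concentration then shows that $\ln u$ oscillates little, and a continuity argument closes the circle. Combining elliptic estimates with concentration is an idea from stochastic homogenization \cite{GloriaOtto}, and continuity arguments of this kind are familiar from the lace expansion \cite{Slade}. To reach the constant $S$, we cut out the rare wells that can bind a state and put them back by the fractional moment method \cite{AM}.

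Section~\ref{sec:ground} develops the ground state method. Section~\ref{sec:edge} proves (i) and (ii), and Section~\ref{sec:window} proves (iii)--(vi). The appendix gives examples for (H1).

\section{Ground states on a torus}\label{sec:ground}

We first recall the ground state transformation and derive heat kernel bounds for it. We then prove three propositions on the ground state of a random potential. The section ends with two lemmas that carry information from the torus to $\Z^d$.

We write $|x|$ for the sup norm, $\jp x=1+|x|$, and $Q_r(x)=\{y\in\Z^d:|y-x|\le r\}$. The notation $a\lesssim b$ means $a\le Cb$. Constants $C,c>0$ may change from line to line and never depend on $\gamma$ or on the size of the torus. We let $G_0=(-\Delta)^{-1}$, so that $0<G_0(x,y)\lesssim\jp{x-y}^{2-d}$. We use the Gaussian Poincar\'e and concentration inequalities \cite{Ledoux} without further comment.

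\subsection{The ground state transformation}

Let $L$ be large and odd, $\T=\Z^d/L\Z^d$, and $\Lambda=Q_{L/4}(0)$. We identify functions on $\T$ with periodic functions on $\Z^d$. For such functions, $\|\cdot\|_q$ is the $\ell^q$ norm over one period.

For $V\in\R^\T$ let $\lambda$ be the lowest eigenvalue of $-\Delta+V$ on $\ell^2(\T)$. Let $u=\ee^w>0$ be its eigenfunction, normalized by $\sum_\T w=0$. Both depend smoothly on $V$. Set $m=u^2$ and $\cL=u^{-1}(-\Delta+V-\lambda)u$. Then
\begin{equation}\label{eq:gst}
\begin{gathered}
\cL f(x)=\sum_{y\sim x}\frac{u(y)}{u(x)}\big(f(x)-f(y)\big)\;,\\
\langle uf,(-\Delta+V-\lambda)uf\rangle=\sum_{\text{edges }xy}u(x)u(y)|f(x)-f(y)|^2\;.
\end{gathered}
\end{equation}
Let a dot denote the derivative with respect to $V$ in the direction $h\in\R^\T$. Differentiating the eigenvalue equation gives $\cL\dot w=\dot\lambda-h$. Hence
\begin{equation}\label{eq:sens}
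\dot w(x)-\dot w(y)=-\int_0^\infty\big[(\ee^{-t\cL}h)(x)-(\ee^{-t\cL}h)(y)\big]\,\dd t\;.
\end{equation}

\begin{definition}
We call $u$ \emph{$K$-regular} if $(\avg_Qm^4)^{1/4}\,\avg_Qm^{-1}\le K$ for every cube $Q\subset\Z^d$.
\end{definition}

Let $k_t(x,y)$ be the kernel of $\ee^{-t\cL}$ on $\Z^d$, let $k_t^\T$ be its kernel on $\T$, and set $r_t=\max(1,\sqrt t)$.

\begin{lemma}\label{lem:heat}
Let $u$ be $K$-regular. The following bounds hold, with constants and an exponent $\alpha>0$ that depend only on $K$ and $d$. For all $t\ge0$,
\begin{equation}\label{eq:gauss}
k_t(x,y)\lesssim\frac{m(y)}{m(Q_{r_t}(x))}\exp\Big(-\frac{c|x-y|^2}{1+t+|x-y|}\Big)\;.
\end{equation}
For $t\le L^2$ and $1\le q\le4$,
\begin{align}
\|k^\T_t(x,\cdot)\|_q&\lesssim r_t^{-d(1-1/q)}\;,\label{eq:lq}\\
\|k_t^\T(x,\cdot)-k^\T_t(y,\cdot)\|_2&\lesssim(|x-y|/r_t)^\alpha\,r_t^{-d/2}\;,\label{eq:holder}\\
\|\ee^{-t\cL}h\|_2&\lesssim\|h\|_2\;.\label{eq:l2}
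\end{align}
For $t\ge L^2$,
\begin{equation}\label{eq:late}
\osc(\ee^{-t\cL}h)\lesssim L^{-d/2}\,\ee^{-ct/L^2}\|h\|_2\;.
\end{equation}
\end{lemma}

\begin{proof}
Regularity implies that $m$ is a Muckenhoupt $A_2$ weight and satisfies the reverse H\"older inequality $(\avg_Qm^4)^{1/4}\le K\avg_Qm$. In particular $m$ is doubling, and its values at neighbouring sites are comparable. On a cube $Q$ of radius $r$ one has
\[
|f(x)-\avg_Qf|\lesssim\sum_{y\in Q}\jp{x-y}^{1-d}|\nabla f(y)|\;.
\]
The right side is at most $Cr$ times the maximal function of $|\nabla f|\I_Q$. The maximal operator is bounded on $\ell^2(m)$ \cite[Ch.~V]{Stein}. As in \cite{FKS}, this gives the Poincar\'e inequality
\[
\sum_Qm\,|f-\avg_Qf|^2\lesssim r^2\sum_Qm\,|\nabla f|^2\;.
\]

After adding loops and rescaling time by a constant, $\cL$ generates the random walk on a weighted graph with doubling, the Poincar\'e inequality and jump probabilities bounded below. Delmotte's theorem \cite{Delmotte} states that such a walk satisfies the parabolic Harnack inequality, and with it the elliptic Harnack inequality, the bound \eqref{eq:gauss} and H\"older continuity. Applied to $k_t$, H\"older continuity gives
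\[
|k_t(x,y)-k_t(x',y)|\lesssim\Big(\frac{|x-x'|}{r_t}\Big)^\alpha\frac{m(y)}{m(Q_{r_t}(x))}\,\ee^{-c|x-y|/r_t}\;,\qquad|x-x'|\le r_t\;.
\]

Tile $\Z^d$ by cubes of radius $r_t$. On a tile at distance $jr_t$ from $x$, reverse H\"older and doubling bound the $\ell^q$ norm of $k_t(x,\cdot)$ by $C\ee^{-cj}r_t^{-d(1-1/q)}$. Summing over the tiles gives \eqref{eq:lq}, and \eqref{eq:holder} follows in the same way. Cauchy--Schwarz on each tile gives
\[
|\ee^{-t\cL}h(x)|^2\lesssim r_t^{-d}\sum_{y\in\Z^d}\ee^{-c|x-y|/r_t}\,h(y)^2\;,
\]
and summing over a period yields \eqref{eq:l2}.

Finally, \eqref{eq:lq} gives $\|\ee^{-L^2\cL}h\|_\infty\lesssim L^{-d/2}\|h\|_2$. The Poincar\'e inequality gives $\cL$ a spectral gap $cL^{-2}$ on $\ell^2(\T,m)$, and \eqref{eq:gauss} gives $k^\T_{L^2}(x,y)\lesssim m(y)/m(\T)$. These three facts imply \eqref{eq:late}.
\end{proof}

\subsection{Three main propositions}

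We call a random potential $V$ on $\T$ \emph{admissible} if its law is translation invariant and $V$ is a $\gamma$-Lipschitz function, for the Euclidean norms, of a standard Gaussian vector. By (H1), $\gamma\omega|_\T$ is admissible. The first proposition is the continuity argument.

\begin{proposition}\label{prop:boot}
Let $V$ be admissible, with values in a convex set $\cA\ni0$. Let $\|w\|_*=\max_i|P_iw|$ be a translation invariant seminorm, where the $P_i$ are at most $L^{2d}$ linear maps into Euclidean spaces that vanish on constants. Let $a\in(0,1]$ and $\beta\ge L^{2-d/2}$. Assume that at every point of $\cA$ where $\|w\|_*\le a$:
\begin{itemize}
\item $u$ is $K$-regular;
\item the derivative of $V\mapsto P_iw$ has operator norm at most $\beta$ and Hilbert--Schmidt norm at most $\beta\sqrt{\ln L}$.
\end{itemize}
There are $c_0,c>0$, depending on $a,K,d$, such that if $\gamma^2\beta^2\ln L\le c_0$, then for some number $E_0$,
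\begin{equation}\label{eq:boot}
\PP\big(\|w\|_*>a/2\ \text{ or }\ |\lambda-E_0|>L^{-2}\big)\le3\,\ee^{-c/(\gamma\beta)^2}\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $\theta=\max\{0,\min\{1,2-2\|w\|_*/a\}\}$ and $F_i=\theta\,P_iw$. Since $\cA$ is convex, $\min(\|w\|_*,a)$ is $\beta$-Lipschitz on $\cA$. For the same reason $\theta$ is $2\beta/a$-Lipschitz and $F_i$ is $3\beta$-Lipschitz.

By translation invariance $\E[\theta w(x)]$ does not depend on $x$, so $\E F_i=0$. The Poincar\'e inequality, applied to each component, gives
\[
\E|F_i|^2\le2\gamma^2\big(\beta^2\ln L+4\beta^2\big)\lesssim c_0\;.
\]
If $c_0$ is small, concentration and a union bound give $\PP(\max_i|F_i|>a/4)\le1/4$. Since $\theta=1$ when $\|w\|_*\le a/2$, it follows that
\begin{equation}\label{eq:forbidden}
\PP\big(a/4<\|w\|_*\le a/2\big)\le1/4\;.
\end{equation}

The same holds for the potential $tV$, for each $t\in[0,1]$. The expectation of $\min(\|w\|_*,a)$ for $tV$ is continuous in $t$ and vanishes at $t=0$. It cannot equal $3a/8$, because concentration would then contradict \eqref{eq:forbidden}. So it is smaller than $3a/8$ at $t=1$. Concentration now gives $\PP(\|w\|_*>a/2)\le\ee^{-c/(\gamma\beta)^2}$.

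If the ground state of $V$ is $K$-regular, the variational principle and reverse H\"older give, for every $\tilde V$,
\[
\lambda(\tilde V)-\lambda(V)\le\frac{\|m\|_2}{\|m\|_1}\|\tilde V-V\|_2\lesssim L^{-d/2}\|\tilde V-V\|_2\;.
\]
On the event $\|w\|_*\le a/2$, therefore, $\lambda$ is a $C\gamma L^{-d/2}$-Lipschitz function of the Gaussian vector. Extend it to the whole space with the same constant, and let $E_0$ be the mean of the extension. The extension deviates from $E_0$ by more than $L^{-2}$ with probability at most $2\exp(-cL^{d-4}/\gamma^2)$. Since $L^{d-4}\ge\beta^{-2}$, this proves \eqref{eq:boot}.
\end{proof}

In $d=4$ the field $w$ is logarithmically correlated, and its sup norm is not small on the scales that we need. The right seminorm is that of bounded mean oscillation.

\begin{proposition}\label{prop:bmo}
Let $V$ be admissible. There are $C,K,c_0,c$, depending only on $d$, with the following property. Set $\beta=C\sqrt L$ if $d=3$, and $\beta=C$ if $d\ge4$. If $\gamma^2\beta^2\ln L\le c_0$, then for some $E_0$, with probability at least $1-3\ee^{-c/(\gamma\beta)^2}$, the ground state is $K$-regular and $|\lambda-E_0|\le L^{-2}$.
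\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:boot} with $\cA=\R^\T$. For each cube $Q$ of radius $\rho\in[1,L]$ centred in a fixed period, let
\[
P_Qw=|Q|^{-1}\big(w(x)-w(y)\big)_{x,y\in Q}\;.
\]
Then $\|w\|_*$ is a BMO seminorm. By the John--Nirenberg inequality \cite[Ch.~IV]{Stein}, there are $a,K$ such that $\|w\|_*\le a$ implies $K$-regularity.

To bound the derivative, use \eqref{eq:sens}. Apply \eqref{eq:l2} for $t\le\rho^2$, \eqref{eq:holder} for $\rho^2\le t\le L^2$, and \eqref{eq:late} for $t\ge L^2$:
\[
\frac{|P_Q\dot w|}{\|h\|_2}\lesssim\int_0^{\rho^2}\rho^{-d/2}\,\dd t+\int_{\rho^2}^{L^2}\Big(\frac\rho{\sqrt t}\Big)^\alpha t^{-d/4}\,\dd t+L^{2-d/2}\;.
\]
The right side is $O(\sqrt L)$ for $d=3$ and $O(1)$ for $d\ge4$.

The squared Hilbert--Schmidt norm is the average over $x,y\in Q$ of $\|\nabla_V(w(x)-w(y))\|_2^2$. By \eqref{eq:sens}, \eqref{eq:late} and \eqref{eq:lq}, it is at most a constant times
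\[
L^{4-d}+\sup_x\iint_{s\le t\le L^2}\|k_s^\T(x,\cdot)\|_{4/3}\,\|k^\T_t(x,\cdot)\|_4\,\dd s\,\dd t
\lesssim L^{4-d}+\iint_{s\le t\le L^2}r_s^{-d/4}\,r_t^{-3d/4}\,\dd s\,\dd t\;.
\]
This is $O(L)$ for $d=3$, $O(\ln L)$ for $d=4$, and $O(1)$ for $d\ge5$.
\end{proof}

For $d\ge5$ the large scales are much less sensitive than the small ones. If the small scales can be handled deterministically, the probability improves.

\begin{proposition}\label{prop:sup}
Let $d\ge5$ and $1\le R\le L/10$. Let $V$ be admissible, with values in a convex set $\cA\ni0$. Assume that at every point of $\cA$, and for all $x$,
\begin{equation}\label{eq:sub}
\sum_{n\ge0}\big\|(G_0U)^n1\big\|_\infty\le K_0\;,\qquad U:=|V-\lambda|\,\I_{Q_{4R}(x)}\;.
\end{equation}
There are $C,c_0,c$, depending on $K_0$ and $d$, with the following property. Set $\beta=CR^{2-d/2}$. If $\gamma^2\beta^2\ln L\le c_0$, then there are a number $E_0$ and a translation invariant event $\cG_0$, of probability at least $1-3\ee^{-c/(\gamma\beta)^2}$, on which $\|w\|_\infty\le C$ and $|\lambda-E_0|\le L^{-2}$. Moreover $\E[\I_{\cG_0}w(0)^2]\le C\gamma^2$.
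\end{proposition}

\begin{proof}
Fix $x$, and set $\tilde U=(V-\lambda)\I_{Q_{4R}(x)}$ and $v=\sum_n(-G_0\tilde U)^n1$. Then $(-\Delta+\tilde U)v=0$. By the Feynman--Kac formula, $v$ is the expectation of $\exp(-\int_0^\infty\tilde U(X_t)\,\dd t)$ along the random walk. Hence \eqref{eq:sub} and Jensen's inequality give $K_0^{-1}\le v\le K_0$.

On $Q_{4R}(x)$, the ratio $u/v$ is harmonic for the uniformly elliptic conductances $v(y)v(y')$. The elliptic Harnack inequality \cite{Delmotte} then shows that $w$ has bounded oscillation on $Q_R(x)$.

We apply Proposition~\ref{prop:boot} with $a=1$ and
\[
P_{x,y}w=\avg_{Q_R(x)}w-\avg_{Q_R(y)}w\;.
\]
If $\|w\|_*\le1$, then $\|w\|_\infty\le C$ by the previous paragraph, so $u$ is regular. By \eqref{eq:sens}, \eqref{eq:lq}, \eqref{eq:l2} and \eqref{eq:late},
\[
|P_{x,y}\dot w|\lesssim\|h\|_2\int_0^\infty\min\big(R^{-d/2},t^{-d/4}\big)\,\dd t\lesssim R^{2-d/2}\|h\|_2\;.
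\]
The maps $P_{x,y}$ are scalar, so this also bounds the Hilbert--Schmidt norm. Let $\cG_0$ be the complement of the event in \eqref{eq:boot}.

The same estimate with $R=1$ gives $|\dot w(0)|\lesssim\|h\|_2$ when $\|w\|_*\le1$. So $\theta w(0)$ is $C$-Lipschitz on $\cA$, with $\theta$ as in the proof of Proposition~\ref{prop:boot}. It has mean zero because $\sum_\T w=0$. The Poincar\'e inequality gives the last claim.
\end{proof}

\subsection{From the torus to infinite volume}

We use the a priori bound of Aizenman and Molchanov \cite{AM,AW}. Suppose that the potentials at $x$ and $y$ are independent, with densities at most $1/\tau$. Then, whatever the rest of the potential, averaging over these two variables gives
\begin{equation}\label{eq:apriori}
\E_{x,y}|G_W(x,y;z)|^s\le C_s\tau^{-s}\;,\qquad0<s<1\;.
\end{equation}
The next lemma is a form of the finite-volume criterion of \cite{ASFH}.

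\begin{lemma}\label{lem:criterion}
Let $\rho\ge1$ be an integer, $s\in(0,1)$ and $b<1$. There is $C_1$, independent of $\rho$ and $\gamma$, such that if
\[
C_1\gamma^{-s}\rho^{2d}\sup_{W\subset Q_\rho(0)}\ \sup_{|y|=\rho}\E|G_W(0,y;z)|^s\le b\;,
\]
then $\E|G_\Omega(x,y;z)|^s\lesssim\gamma^{-s}\,b^{\lfloor|x-y|/(\rho+2)\rfloor}$ for all $\Omega\subset\Z^d$.
\end{lemma}

\begin{proof}
Let $|x-y|\ge\rho+2$, $W=\Omega\cap Q_\rho(x)$ and $\Omega'=\Omega\setminus Q_{\rho+1}(x)$. Two resolvent identities write $G_\Omega(x,y)$ as a sum of $O(\rho^{2d})$ terms
\[
G_W(x,x_1)\,G_\Omega(x_2,x_3)\,G_{\Omega'}(x_4,y)\;,
\]
where $x_1,x_2,x_3,x_4$ are at distances $\rho,\rho+1,\rho+1,\rho+2$ from $x$. The outer factors are independent of each other and of $\omega_{x_2},\omega_{x_3}$. Apply \eqref{eq:apriori} to the middle factor and iterate.
\end{proof}

Such a bound, uniform in $\Omega$, in $\im z>0$ and in $\re z$ in an interval, implies localization on that interval \cite{Aizenman,ASFH,AW}.

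Let $n(E)$ be the number of eigenvalues of $H_\Lambda$ that are at most $E$. For a periodic potential $V$, define $n_V(E)$ in the same way, with $V$ in place of $\gamma\omega$.

\begin{lemma}\label{lem:count}
For all $E$,
\begin{equation}\label{eq:bracket}
L^{-d}\,\E\,n(E)\lesssim\cN(E)\lesssim L^{-d}\,\E\,n(E+CL^{-2})\;.
\end{equation}
If the ground state of $V$ is $K$-regular, then $n_V(E)=0$ for $E<\lambda$, and
\begin{equation}\label{eq:weyl}
L^dt^{d/2}\lesssim n_V(\lambda+t)\lesssim L^dt^{d/2}\qquad\text{for }CL^{-2}\le t\le3\;.
\end{equation}
\end{lemma}

\begin{proof}
The lower bound in \eqref{eq:bracket} follows by packing a large box with non-adjacent translates of $\Lambda$. For the upper bound, take a partition $\sum_j\chi_j^2=1$ with $|\nabla\chi_j|\lesssim1/L$, subordinate to translates of $\Lambda$ with bounded overlap. The IMS formula gives
\begin{equation}\label{eq:ims}
\langle f,Hf\rangle\ge\sum_j\langle\chi_jf,H\chi_jf\rangle-CL^{-2}\|f\|^2\;.
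\end{equation}
So $\langle f,Hf\rangle>E\|f\|^2$ if each $\chi_jf$ is orthogonal to the eigenvectors of its cube with eigenvalue at most $E+CL^{-2}$. The min-max principle gives the claim.

The operator on $\Lambda$ is a compression of the one on $\T$, so it is bounded below by $\lambda$. By \eqref{eq:gauss} and doubling,
\[
n_V(\lambda+t)\le\ee\sum_{x\in\T}k^\T_{1/t}(x,x)\lesssim L^dt^{d/2}\;.
\]
For the lower bound, take $c(L/r)^d$ Lipschitz bumps $f$ of radius $r=\lceil Ct^{-1/2}\rceil$, with non-adjacent supports in $\Lambda$. By \eqref{eq:gst} and doubling, each $uf$ has Rayleigh quotient at most $\lambda+t$.
\end{proof}

\section{The edge in dimension \texorpdfstring{$d\ge3$}{d>=3}}\label{sec:edge}

In this section we prove localization below the edge and the free power law above it. Both follow from the control of the ground state on the largest torus that Section~\ref{sec:ground} allows.

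\begin{theorem}\label{thm:edge}
Assume (H1) and $d\ge3$. There are constants $C,c,\gamma_0>0$, depending on $d$ and on the law of $\omega_0$, with the following property. Let $\gamma\le\gamma_0$ and define $\delta_\gamma$ by \eqref{eq:delta}. Then there is $E_\gamma\in\R$ such that:
\begin{itemize}
\item[(a)] For some $C_\gamma,c_\gamma>0$, all $W\subset\Z^d$, and all $z$ with $\re z\le E_\gamma-\delta_\gamma$ and $\im z>0$,
\[
\E|G_W(x,y;z)|^{1/2}\le C_\gamma\,\ee^{-c_\gamma|x-y|}\;.
\]
In particular $H$ is localized on $(-\infty,E_\gamma-\delta_\gamma]$.
\item[(b)] $\cN(E_\gamma-\delta_\gamma)\le\delta_\gamma^{\,d}$, and $c\,\delta^{d/2}\le\cN(E_\gamma+\delta)\le C\delta^{d/2}$ for $\delta_\gamma\le\delta\le1$.
\end{itemize}
\end{theorem}

\begin{remark}
For Gaussian disorder, single deep sites give $\cN(-1)\ge\ee^{-C/\gamma^2}$. So for $d\ge4$ the window in (b) is optimal, up to the value of $c$.
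\end{remark}

\subsection*{Proof of Theorem~\ref{thm:edge}}

Let $V=\gamma\omega$ on $\T$. In the first two cases of \eqref{eq:delta} we use Proposition~\ref{prop:bmo}.

In the third case we use Proposition~\ref{prop:sup}, with $\cA=\{\|V\|_\infty\le\gamma\sup|T|\}$ and $R=\lfloor c\gamma^{-1/2}\rfloor$. On $\cA$ we have $|V-\lambda|\lesssim\gamma$. Hence $\|G_0U\|_{\ell^\infty\to\ell^\infty}\lesssim\gamma R^2$, and \eqref{eq:sub} holds if $c$ is small. In this case $\gamma^2\beta^2$ is of order $\gamma^{d/2}$.

Let $L$ be the largest odd integer with $\gamma^2\beta^2\ln L\le c_1$. Choose $c_1\le c_0$ so small that the exceptional probability is at most $L^{-10d}$. In the three cases, respectively,
\[
L\asymp\gamma^{-2}/|\ln\gamma|\;,\qquad\ln L\asymp\gamma^{-2}\;,\qquad\ln L\asymp\gamma^{-d/2}\;.
\]
In particular $\gamma^{-1}\le L$. Set $E_\gamma=E_0$ and $\delta_1=AL^{-2}\ln^2L$, with $A$ a large constant. Then $\delta_1\le\delta_\gamma$ for suitable constants in \eqref{eq:delta}. It suffices to prove the theorem with $\delta_1$ in place of $\delta_\gamma$.

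Outside the exceptional event, $u$ is regular and $|\lambda-E_\gamma|\le L^{-2}$. On that event we use $n(E)\le L^d$. Lemma~\ref{lem:count} then gives $\cN(E_\gamma-\delta_1)\lesssim L^{-10d}$ and the two bounds on $\cN(E_\gamma+\delta)$. This proves (b).

For (a), let $\rho=\lfloor L/4\rfloor$, $W\subset\Lambda$ and $|y|=\rho$. Outside the exceptional event, $H_W\ge\re z+\delta_1/2$. The Combes--Thomas bound below the spectrum \cite{AW} gives
\[
|G_W(0,y;z)|\lesssim\delta_1^{-1}\ee^{-c\sqrt{\delta_1}L}\le L^{2-c\sqrt A}\;.
\]
On the exceptional event we use H\"older's inequality and \eqref{eq:apriori} with $s=3/4$. Altogether,
\[
\E|G_W(0,y;z)|^{1/2}\lesssim L^{1-c\sqrt A/2}+\gamma^{-1/2}L^{-10d/3}\;.
\]
For large $A$, Lemma~\ref{lem:criterion} applies with $s=b=1/2$. \qed

\section{The critical window in dimension \texorpdfstring{$d\ge5$}{d>=5}}\label{sec:window}

In this section we assume (H2). The torus of Section~\ref{sec:edge} was chosen too small to contain a well that binds a state. To reach the exact scale we must allow many such wells. Proposition~\ref{prop:trunc} separates them from the background, and Proposition~\ref{prop:expansion} sums their effect. Recall that $E_*$ is the smallest median of $\mu_0$ and that $\Gamma_\pm=\ee^{-(S\mp\eps)/\gamma^2}$.

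\begin{theorem}\label{thm:window}
Assume (H2) and fix $\eps\in(0,S)$. The following hold for small $\gamma$, with $s\in(0,1)$ and $c,C>0$ depending only on $\eps$ and $d$.
\begin{itemize}
\item[(a)] If $\Gamma_+\le\delta\le\gamma^{30}$, $\re z\le E_*-\delta$ and $\im z>0$, then for all $W\subset\Z^d$,
\[
\E|G_W(x,y;z)|^s\le\ee^{C/\gamma^2}\,\ee^{-c\sqrt\delta\,|x-y|}\;.
\]
In particular $H$ is localized on $(-\infty,E_*-\Gamma_+]$.
\item[(b)] Fix $M\ge1$. Uniformly in $\Gamma_+\le\delta\le\gamma^{30}$ and $e(k)\le M\delta$,
\[
\lim_{\gamma\to0}\mu_k\big(\{E:|E-E_*-e(k)|>\delta/M\}\big)=0\;.
\]
\item[(c)] Uniformly in $E\in\R$ and $e(k)\le\ee^{-S/\gamma^2}$,
\[
\lim_{\gamma\to0}\mu_k\big([E-\Gamma_-,E+\Gamma_-]\big)=0\;.
\]
\item[(d)] $\Gamma_-\le\cN(E_*)\le\Gamma_+$, and for $\Gamma_+\le\delta\le1$,
\[
c\,\delta^{d/2}-\Gamma_+\le\cN(E_*+\delta)\le C\delta^{d/2}+\Gamma_+\;.
\]
\end{itemize}
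\end{theorem}

\begin{corollary}
Let $f\in\ell^2(\Z^d)$ be normalized, and let $\Gamma_+\le\delta\le\gamma^{30}$. The limits below are as $\gamma\to0$.
\begin{itemize}
\item[(1)] If $\hat f$ is supported in $\{e(k)\le M\delta\}$, then $\E\|\ee^{-\ii t(H-E_*)}f-\ee^{\ii t\Delta}f\|^2\to0$, uniformly in $|t|\le M/\delta$.
\item[(2)] If $\hat f$ is supported in $\{e(k)\le\ee^{-S/\gamma^2}\}$, then $t_1^{-1}\int_0^{t_1}\|\E\,\ee^{-\ii tH}f\|^2\,\dd t\to0$, uniformly in $t_1\ge1/\Gamma_-$.
\item[(3)] If $\re z\le E_*-\delta$, then $|\G(x,y;z)|\le\ee^{C/\gamma^2}\ee^{-c\sqrt\delta|x-y|}$, uniformly in $\im z>0$.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{eq:muk}, $\E\,\ee^{-\ii tH}$ is the Fourier multiplier $\hat\mu_k(t)=\int\ee^{-\ii tE}\mu_k(\dd E)$. Expanding the square, we see that (1) follows from (b). Claim (2) follows from (c) and Wiener's bound
\[
t_1^{-1}\int_0^{t_1}|\hat\mu_k(t)|^2\,\dd t\lesssim\sup_E\mu_k\big([E-t_1^{-1},E+t_1^{-1}]\big)\;.
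\]

For (3), let $x\ne y$ and shift the Gaussian integrals over $\omega_x,\omega_y$ by $-\ii$. This costs a factor of modulus $\ee$. It replaces the $2\times2$ block $\Theta$ of $G$ on $\{x,y\}$ by $\tilde\Theta=(\Theta^{-1}-\ii\gamma)^{-1}$, which has norm at most $1/\gamma$. By Cramer's rule, $\tilde\Theta_{xy}=\Theta_{xy}\det(1+\ii\gamma\tilde\Theta)$. Hence $|\G(x,y)|\lesssim\E\min(\gamma^{-1},4|G(x,y)|)$, and (a) applies. For $x=y$ the shift gives $|\G|\lesssim1/\gamma$.
\end{proof}

The theorem gets stronger as $\eps$ decreases, so we assume $\eps\le S/(30d)$. Constants may now depend on $\eps$. We set
\begin{gather*}
\kappa=d^{-2},\quad\tau=\gamma^{1+\kappa},\quad\gamma'=\sqrt{\gamma^2-\tau^2},\quad R_0=\lfloor\gamma^{-1/d}\rfloor,\quad R=\lfloor\gamma^{-2\kappa}\rfloor,\\
p=\ee^{-(S-\eps/2)/\gamma^2},\qquad L=\text{the odd integer closest to }\ee^{3S/\gamma^2}\;.
\end{gather*}
A quantity is \emph{negligible} if it is $O(\exp(-\gamma^{-2-\kappa}))$.

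For $a>0$ let $\mathcal K_a$ be the convex set of all $V\in\R^\T$ with $\|V\|_{\ell^2(Q)}\le a$ for every cube $Q$ of radius $R_0$. Let $\Phi_a$ be the nearest point projection onto $\mathcal K_a$. Take independent standard Gaussian fields $g',g'',g'''$ on $\T$ and a small $\vartheta>0$. The background potential is
\begin{equation}
V':=\Phi_{(1-2\vartheta)/\sob}(\gamma'g')+\Phi_{\vartheta/\sob}(\tau g'')\;.
\end{equation}
Call a cube $Q$ of radius $R_0$ \emph{bad} if $\gamma'\|g'\|_{\ell^2(Q)}>(1-2\vartheta)/\sob$. Let $B$ be the set of sites of $\Lambda$ that lie in a bad cube. On $\Lambda$ we realize the true potential as
\begin{equation}\label{eq:coupling}
\gamma\omega=\gamma'g'+\tau\big(g''\I_{B^c}+g'''\I_B\big)\;,
\end{equation}
and outside $\Lambda$ we sample it independently. Given $g'$, the bracket is a standard Gaussian field, so $\omega$ has the correct law. The point of \eqref{eq:coupling} is that $g'''$ is independent of both $V'$ and $B$.

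Set $D=(\gamma\omega-V')\I_\Lambda$ and $H'=-\Delta+V'$, and let $G'_W$, $G'$ be the resolvents of $H'$. From now on $u,w,\lambda$ refer to $V'$.

\begin{proposition}\label{prop:trunc}
If $\vartheta$ is small, depending on $\eps$, then $\PP(x\in B)\le p$. Moreover there are a number $E_0=o(1)$ and an event $\cG$, determined by $(g',g'')$ and with negligible complement, such that:
\begin{itemize}
\item[(1)] The conclusions of Proposition~\ref{prop:sup} hold for $V'$, and $\cG\subset\cG_0$.
\item[(2)] On $\cG$, $D$ is supported in $B$, and $|D_x|\lesssim\gamma^{-1}+\tau|g_x'''|$.
\item[(3)] On $\cG$, $|B\cap Q_r(x)|\lesssim\gamma^{-5}(1+pr^d)$ for all $x\in\Lambda$ and $r\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
A cube of radius $R_0$ has $O(\gamma^{-1})$ sites. By concentration of the norm of a Gaussian vector, it is bad with probability at most $\exp(-((1-2\vartheta)^2S-o(1))/\gamma^2)$. This gives $\PP(x\in B)\le p$.

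(1) Projections onto convex sets are $1$-Lipschitz, and $\Phi_a$ commutes with translations. So $V'$ is admissible, with values in $\cA=\mathcal K_{(1-\vartheta)/\sob}$. We check \eqref{eq:sub}.

Let $V\in\cA$. Then $\lambda\le\avg_\T V\lesssim R_0^{-d/2}$. If $f$ is supported in a cube of radius $R_0$, then by \eqref{eq:S}
\[
\langle f,|V|f\rangle\le\sob^{-1}\|f\|_{\ell^4}^2\le\langle f,-\Delta f\rangle\;.
\]
So \eqref{eq:ims}, used on the scale $R_0$, gives $\lambda\ge-CR_0^{-2}$. Hence $E_0=o(1)$. Also $|\lambda|R^{d/2}\to0$, so that $\|U\|_{\ell^2}\le(1-\vartheta/2)/\sob$.

By \eqref{eq:S}, the operator $G_0=G_0^{1/2}G_0^{1/2}$ maps $\ell^{4/3}$ to $\ell^4$ with norm $\sob$. Therefore $G_0U$ has norm at most $1-\vartheta/2$ on $\ell^4$. For $d\ge5$ the kernel of $G_0$ is in $\ell^{12/7}$. By the inequalities of H\"older and Young, $G_0U$ is then bounded along the chain $\ell^\infty\to\ell^{12}\to\ell^6\to\ell^4$. This proves \eqref{eq:sub}. Since $\beta\lesssim R^{-1/2}\lesssim\gamma^\kappa$, Proposition~\ref{prop:sup} applies and $\PP(\cG_0^c)$ is negligible.

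(2) Decreasing the modulus of a coordinate preserves $\mathcal K_a$, so $|\Phi_a(V)|\le|V|$ pointwise. Suppose that $\|V\|_{\ell^2(Q)}\le a$ for all cubes $Q\ni x$. Replacing $\Phi_a(V)_x$ by $V_x$ then stays in $\mathcal K_a$ and does not increase the distance to $V$. By uniqueness, $\Phi_a(V)_x=V_x$.

Outside an event of negligible probability, $\tau g''\in\mathcal K_{\vartheta/\sob}$ and $\|g'\|_\infty\le\gamma^{-2}$. Claim (2) follows.

(3) Split the cubes of radius $R_0$ into $O(\gamma^{-1})$ families of disjoint cubes. In each family, the number of bad cubes that meet $Q_r(x)$ is binomial, with mean $O(1+pr^d)$. It exceeds $\gamma^{-3}+C(1+pr^d)$ with probability at most $\exp(-\gamma^{-3})$. Take a union bound over the families, over $x\in\Lambda$ and over $r\le L$.
\end{proof}

On $\cG$ the function $u$ is bounded above and below, and $\ee^{-t(H'-\lambda)}(x,y)=u(x)k_t(x,y)/u(y)$. The semigroup of $H'_W$ is dominated by that of $H'$. Integrating \eqref{eq:gauss} in time, we obtain
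\begin{equation}\label{eq:Gprime}
|G'_W(x,y;z)|\lesssim\jp{x-y}^{2-d}\,\ee^{-c\sqrt\delta|x-y|}\;,\qquad\re z\le E_0-\delta\;,\quad\Gamma_+/2\le\delta\le1\;.
\end{equation}
Fix $s\in[11/12,1)$ with $Sd(1-s)\le\eps/4$. Then
\begin{equation}\label{eq:s}
p\,\delta^{-1-d(1-s)}\lesssim\ee^{-\eps/(4\gamma^2)}\qquad\text{for }\delta\ge\Gamma_+/2\;.
\end{equation}
Choose $c_2>0$ so that the $s$-th power of the bound \eqref{eq:Gprime} is at most $C\varphi(x-y)$, where
\[
\varphi(x):=\jp x^{(2-d)s}\,\ee^{-2c_2\sqrt\delta|x|}\;.
\]
We write $\E'''$ for the expectation over $g'''$.

\begin{proposition}\label{prop:expansion}
Let $\Gamma_+/2\le\delta\le\gamma^{30}$. On $\cG$ there is a symmetric matrix $\Pi\ge0$ on $B\times B$, determined by $g'$, such that
\begin{equation}\label{eq:Pi}
\sup_a\sum_b\Pi(a,b)\,\ee^{c_2\sqrt\delta|a-b|}\le\gamma^{-10}\;,
\end{equation}
and such that, for $W\subset\Lambda$, $\re z\le E_0-\delta$ and $\im z>0$,
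\begin{equation}\label{eq:expansion}
\E'''\big|G_W(x,y;z)-G'_W(x,y;z)\big|^s\lesssim\sum_{a,b\in B}\varphi(x-a)\,\Pi(a,b)\,\varphi(b-y)\;.
\end{equation}
\end{proposition}

\begin{proof}
Join two points of $B$ if their distance is at most $R_1=\gamma^{-8}$, and call the connected components \emph{clusters}. A cluster with more than $n$ points has $n+1$ of them in a cube of radius $nR_1$. By Proposition~\ref{prop:trunc}(3), every cluster therefore has $O(\gamma^{-5})$ points and diameter $O(\gamma^{-13})$.

For a set $\mathcal D$ of clusters, let $G_{\mathcal D}$ be the resolvent of $H'_W+\sum_{Y\in\mathcal D}D_Y$, where $D_Y=D\I_{Y\cap W}$. For $Y\in\mathcal D$, the resolvent identity gives
\[
D_YG_{\mathcal D}=t_Y\,G_{\mathcal D\setminus\{Y\}}\;,\qquad t_Y:=D_Y-D_YG_{\mathcal D}D_Y\;.
\]
Insert this in $G_{\mathcal D}=G'_W-\sum_{Y\in\mathcal D}G'_WD_YG_{\mathcal D}$ and iterate. The result is the finite self-avoiding expansion
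\begin{equation}\label{eq:saw}
G_W-G'_W=\sum_{n\ge1}(-1)^n\sum_{Y_1,\dots,Y_n\text{ distinct}}G'_W\,t_{Y_1}\,G'_W\,t_{Y_2}\cdots t_{Y_n}\,G'_W\;.
\end{equation}
Here $t_{Y_j}$ is computed with $Y_1,\dots,Y_{j-1}$ removed. It does not depend on $g'''$ on those clusters.

Use \eqref{eq:apriori} with an exponent in $(s,1)$, H\"older's inequality and Proposition~\ref{prop:trunc}(2). They show that the average of $|t_Y(a,b)|^s$ over $g'''|_Y$ is $O(\gamma^{-4})$, uniformly in the other variables. We take the $s$-th power of \eqref{eq:saw} term by term and average over $Y_1,Y_2,\dots$ in this order. This gives \eqref{eq:expansion}, with
\[
\Pi=\sum_{n\ge0}J(FJ)^n\;.
\]
Here $J(a,b)=C\gamma^{-4}$ if $a,b$ are in the same cluster, $F(a,b)=C\varphi(a-b)$ if they are in different clusters, and all other entries vanish.

The weighted norm in \eqref{eq:Pi} is submultiplicative. Since $\sqrt\delta\,\gamma^{-13}\le1$, the norm of $J$ is $O(\gamma^{-9})$. By Proposition~\ref{prop:trunc}(3), the norm of $F$ is at most a constant times
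\[
\gamma^{-5}\sum_{r\ge R_1\text{ dyadic}}(1+pr^d)\,r^{(2-d)s}\,\ee^{-c\sqrt\delta r}\lesssim\gamma^{-5}\big(R_1^{-2}+p\,\delta^{-1-(d-2)(1-s)/2}\big)\lesssim\gamma^{11}\;,
\]
where we used \eqref{eq:s}. So the series converges and \eqref{eq:Pi} holds.
\end{proof}

When $\im z\ge\ee^{-2S/\gamma^2}$, the Combes--Thomas bound shows that $\sum_y|G(0,y;z)-G_\Lambda(0,y;z)|$ is negligible. The same holds for $G'$. For such $z$ we may therefore use \eqref{eq:expansion}, with $x=0$, for the resolvents on $\Z^d$.

\subsection*{Proof of Theorem~\ref{thm:window}(b)}

Let $\mathsf e_k(x)=\ee^{\ii k\cdot x}$ and $\psi=G(z)\mathsf e_k$. The operator $H$ acts self-adjointly on the space of functions $\ee^{\ii k\cdot x}F(\omega_{x+\cdot})$ with $F\in L^2(\PP)$, and $\mu_k$ is the spectral measure of $F=1$. Hence
\begin{equation}\label{eq:psi}
\E\,\psi(x)=\ee^{\ii k\cdot x}\,\widehat\G(k,z)\;,\qquad\E|\psi(x)|^2\le(\im z)^{-2}\;.
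\end{equation}
Fix $\zeta$ with $\re\zeta\le-1$ and $\im\zeta>0$, and take $z=E_0+\delta\zeta$. Set $\psi'=G'(z)\mathsf e_k$ and $f_0=\mathsf e_k/(e(k)+\lambda-z)$. We show that $\delta(\psi-\psi')(0)$ and $\delta(\psi'-f_0)(0)$ tend to zero in probability.

For the first, sum \eqref{eq:expansion} over $y$. Use \eqref{eq:Pi}, $\PP(a\in B)\le p$ and $\|\varphi\|_{\ell^1}\lesssim\delta^{-1-(d-2)(1-s)/2}$. Up to a negligible error,
\[
\E\big[\I_\cG\,|\delta(\psi-\psi')(0)|^s\big]\lesssim\delta^s\,\gamma^{-10}\,p\,\|\varphi\|_{\ell^1}^2\lesssim\gamma^{-10}\,p\,\delta^{-1-(d-1)(1-s)}\;.
\]
This tends to zero by \eqref{eq:s}.

For the second we work on $\cG_0$. The function $q=\psi'/u-f_0$ is $\mathsf e_k$ times a periodic function. In this paragraph, norms and scalar products are averages over a period. Let $\mathsf a$ denote the conductances $u(x)u(y)$. Test the equation for $\psi'$ against $uq$, use \eqref{eq:gst}, and subtract the equation for $f_0$ tested against $q$:
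\[
\langle\nabla q,\mathsf a\nabla q\rangle+(\lambda-z)\langle q,mq\rangle=\langle q,(u-1)\mathsf e_k\rangle-\langle\nabla q,(\mathsf a-1)\nabla f_0\rangle-(\lambda-z)\langle q,(m-1)f_0\rangle\;.
\]
We have $\re(\lambda-z)\ge\delta/2$, $|\lambda-z|\lesssim\delta$, $|f_0|\lesssim\delta^{-1}$ and $|\nabla f_0|\lesssim\delta^{-1/2}$. Taking real parts gives
\[
\|\nabla q\|^2+\delta\|q\|^2\lesssim\|u-1\|\,\big(\|q\|+\delta^{-1/2}\|\nabla q\|\big)\;.
\]
Hence $\delta\|q\|\lesssim\|w\|$, and so $\delta\|\psi'-f_0\|\lesssim\|w\|$. By translation invariance and Proposition~\ref{prop:sup},
\[
\E\big[\I_{\cG_0}|\delta(\psi'-f_0)(0)|^2\big]\lesssim\gamma^2\;.
\]

By \eqref{eq:psi}, $\delta\psi(0)$ is bounded in $L^2(\PP)$, so we may take expectations:
\[
\delta\,\widehat\G(k,E_0+\delta\zeta)-\frac1{e(k)/\delta-\zeta}\longrightarrow0\;.
\]
The first term is the Stieltjes transform of the law of $(E-E_0)/\delta$ under $\mu_k$. Convergence of Stieltjes transforms on an open set implies weak convergence. Passing to subsequences along which $e(k)/\delta$ converges, we obtain (b) with $E_0$ in place of $E_*$. The case $k=0$, $\delta=\Gamma_+$ then shows that
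\begin{equation}\label{eq:EE}
E_*-E_0=o(\Gamma_+)\;,
\end{equation}
and (b) follows. \qed

\subsection*{Proof of Theorem~\ref{thm:window}(a) and (d)}

By \eqref{eq:EE}, in (a) we have $\re z\le E_0-\delta/2$. Let $\rho=\lceil A\gamma^{-2}\delta^{-1/2}\rceil$, with $A$ a large constant. Then $\rho\le\ee^{S/\gamma^2}\le L/4$.

Let $W\subset Q_\rho(0)$ and $|y|=\rho$. On $\cG$ we use \eqref{eq:Gprime} and Proposition~\ref{prop:expansion}. On $\cG^c$ we use H\"older's inequality and \eqref{eq:apriori}. This gives
\[
\E|G_W(0,y;z)|^s\lesssim\gamma^{-10}\rho^d\,\ee^{-cA/\gamma^2}+\exp(-c\gamma^{-2-\kappa})\;.
\]
For large $A$, Lemma~\ref{lem:criterion} applies with $b=\ee^{-cA/(2\gamma^2)}$. This proves (a).

On $\cG$, the operators $H_\Lambda$ and $H'_\Lambda$ differ by an operator of rank at most $|B|$, and $\E|B|\le pL^d$. Lemma~\ref{lem:count} and \eqref{eq:EE} therefore give
\[
c\,\delta^{d/2}-Cp\le\cN(E_*+\delta)\le C\delta^{d/2}+Cp\;,\qquad\Gamma_+\le\delta\le1\;.
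\]
Since $p=o(\Gamma_+)$, this proves (d) except for the bound $\cN(E_*)\ge\Gamma_-$.

For that bound, take a normalized $f$ of finite support that nearly attains the supremum in \eqref{eq:S}. Then $\langle f,Hf\rangle=\langle f,-\Delta f\rangle+\gamma\|f\|_{\ell^4}^2\,\xi$, with $\xi$ a standard Gaussian. For a small $c>0$, this is less than $-c$ with probability at least $\ee^{-(S+\eps/2)/\gamma^2}$. Packing $\Z^d$ with translates of the support of $f$ gives $\cN(-c)\ge\Gamma_-$. Finally, $E_*\ge-c$ because $E_*=o(1)$. \qed

\subsection*{Proof of Theorem~\ref{thm:window}(c)}

Set $\delta=\Gamma_+$, $\eta=\Gamma_-$ and $z=E+\ii\eta$. By (b), we may assume that $|E-E_0|\le2\delta$. We first show that a typical site carries very little spectral weight near $E_0$. As a consequence, a well tuned to the energy $E$ produces a resonance of width $O(\eta)$. We then show that these resonances would carry too much mass if the plane wave had a sharp energy. All estimates are uniform in $E$ and $k$.

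\medskip\noindent\emph{Step 1.} We claim that, with probability tending to one,
\begin{equation}\label{eq:typical}
\|G(z)\delta_0\|^2\le C\;.
\end{equation}
Let $z_j=E_0-\delta+\ii j\delta$ for $j=1,2$, and let $r=\delta^{-1/(2d)}$. The set $B$ meets $Q_r(0)$ with probability $O(pr^d)=o(1)$. Otherwise \eqref{eq:expansion} and the Schur test give, on $\cG$ and up to a negligible error,
\[
\E'''|G(0,0;z_j)-G'(0,0;z_j)|^s\lesssim\gamma^{-10}\sum_{a\in B,\ |a|>r}\varphi(a)^2\;.
\]
Since $s\ge11/12$, the last sum has expectation at most $Cpr^{-1/2}\lesssim\delta^{1+1/(4d)}$. By Markov's inequality, with probability tending to one,
\begin{equation}\label{eq:close}
|G(0,0;z_j)-G'(0,0;z_j)|\le\delta^{1+1/(5d)}\;,\qquad j=1,2\;.
\end{equation}

Let $\nu$ and $\nu'$ be the spectral measures of $\delta_0$ for $H$ and $H'$. Define
\[
I_j(\nu):=\int\frac{\nu(\dd t)}{|t-z_j|^2}=\frac{\im G(0,0;z_j)}{j\delta}\;,\qquad\text{so that}\qquad I_1(\nu)-I_2(\nu)=\int\frac{3\delta^2\,\nu(\dd t)}{|t-z_1|^2\,|t-z_2|^2}\;.
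\]
On $\cG$, the measure $\nu'$ is supported in $[\lambda,\infty)$, and \eqref{eq:gauss} gives $\nu'([\lambda,\lambda+t])\lesssim t^{5/2}$ for all $t>0$. Hence $I_1(\nu')\lesssim1$ and $I_1(\nu')-I_2(\nu')\lesssim\delta^{1/2}$. By \eqref{eq:close}, it follows that $I_1(\nu)\lesssim1$ and $I_1(\nu)-I_2(\nu)\lesssim\delta^{1/(5d)}$. The last bound implies
\[
\nu\big([E_0-3\delta,E_0+3\delta]\big)\lesssim\delta^{2+1/(5d)}\le\eta^2\;,
\]
where we used $\eps\le S/(30d)$. Outside this interval, $|t-z|\gtrsim|t-z_1|$. Therefore $\int|t-z|^{-2}\nu(\dd t)\lesssim1+I_1(\nu)$, which is \eqref{eq:typical}.

\medskip\noindent\emph{Step 2.} Take a real $f$ of finite support $X$ that nearly attains the supremum in \eqref{eq:S}. Set $v=f^2/\|f\|_{\ell^4}^2$, so that $\|v\|_{\ell^2}=1$. The matrix $\Theta_0=v^{1/2}G_0v^{1/2}$ on $\ell^2(X)$ has positive entries. Its top eigenvalue $\sigma_0$ is therefore simple, with a positive normalized eigenvector $\phi_0$. Moreover
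\[
\sigma_0=\|G_0^{1/2}vG_0^{1/2}\|\ge\frac{\|f\|^2_{\ell^4}}{\langle f,-\Delta f\rangle}\;.
\]
We choose $f$ so that $1/(2\sigma_0^2)\le S+\eps/4$.

Let $\Theta=v^{1/2}G(z)v^{1/2}$. Since $d\ge5$, we have $G_0\delta_y\in\ell^2$, and
\[
G_0\delta_y-G(z)\delta_y=G(z)(\gamma\omega-z)G_0\delta_y\;.
\]
The vector $(\gamma\omega-z)G_0\delta_y$ tends to zero in probability. By \eqref{eq:typical} at the sites of $X$, we conclude that $\Theta\to\Theta_0$ in probability. By the same bound and the identity $\im G=\eta G^*G$, we have $0<\im\Theta\le C\eta$ with probability tending to one.

Let $\xi=\gamma\sum_xv_x\omega_x$, a centred Gaussian of variance $\gamma^2$. There is thus an event $\mathcal E$, of probability tending to one, on which $\xi=o(1)$ and $\Theta$ has an eigenvalue $\sigma$ with normalized left eigenvector $\phi$ such that
\[
\sigma=\sigma_0+o(1)\;,\qquad0<\im\sigma\le C\eta\;,\qquad\phi=\phi_0+o(1)\;.
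\]

\medskip\noindent\emph{Step 3.} Let $\tilde\xi$ be an independent copy of $\xi$. The potential $\gamma\omega+(\tilde\xi-\xi)v$ has the same law as $\gamma\omega$. Let $\psi=G(z)\mathsf e_k$, and let $\tilde\psi$ be the same function for the new potential. The resolvent identity gives $(1+(\tilde\xi-\xi)\Theta)\,v^{1/2}\tilde\psi=v^{1/2}\psi$. On $\mathcal E$, therefore,
\[
\|v^{1/2}\tilde\psi\|\ge\frac{|\phi\cdot v^{1/2}\psi|}{|1+(\tilde\xi-\xi)\sigma|}\;.
\]
The denominator is $O(\eta)$ when $\tilde\xi$ is within $\eta$ of $\xi-\re(1/\sigma)=-1/\sigma_0+o(1)$. There the density of $\tilde\xi$ is at least $\ee^{-(S+\eps/2)/\gamma^2}$. Averaging over $\tilde\xi$ and using \eqref{eq:psi}, we get
\[
\eta^{-2}\gtrsim\E\|v^{1/2}\tilde\psi\|^2\gtrsim\eta^{-1}\,\ee^{-(S+\eps/2)/\gamma^2}\;\E\big[\I_{\mathcal E}\,|\phi\cdot v^{1/2}\psi|^2\big]\;.
\]
Since $\eta=\ee^{-(S+\eps)/\gamma^2}$, this says that $\eta\,\I_{\mathcal E}\,\phi\cdot v^{1/2}\psi\to0$ in $L^2(\PP)$.

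The variables $\eta\psi(x)$ are bounded in $L^2(\PP)$. So we may drop $\I_{\mathcal E}$ and replace $\phi$ by $\phi_0$, at the cost of an error $o(1)$ in $L^1(\PP)$. Taking expectations and using \eqref{eq:psi},
\[
\eta\,\widehat\G(k,z)\sum_{x\in X}\phi_0(x)\,v_x^{1/2}\,\ee^{\ii k\cdot x}\longrightarrow0\;.
\]
As $k\to0$, the sum tends to a positive number. Hence $\mu_k([E-\eta,E+\eta])\le2\eta\,\im\widehat\G(k,z)\to0$. \qed

\appendix
\section{Disorder distribution}

Let $\omega_0$ have density $\varrho$ and distribution function $F$. Let $\varrho_g$ and $F_g$ be those of a standard Gaussian. The map $T=F^{-1}\circ F_g$ sends the Gaussian law to that of $\omega_0$, and $T'=\varrho_g/(\varrho\circ T)$. A Lipschitz constant larger than one can be absorbed in $\gamma$.

\medskip\noindent\underline{\textit{Example} 1.} If $\varrho$ is supported on a bounded interval, and is bounded above and away from zero there, then $T$ is bounded and Lipschitz. This includes the uniform distribution, to which the last line of \eqref{eq:delta} applies when $d\ge5$.

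\medskip\noindent\underline{\textit{Example} 2.} For Gaussian disorder $T$ is the identity. Both theorems apply, the second when $d\ge5$.

\end{document}
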